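\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Pois}{\mathrm{Pois}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Random $k$-SAT Has a Frozen and Low Degree Hard Phase\\ for Every $k\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
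\maketitle

\begin{abstract}
Consider a random $k$-SAT formula with $n$ variables and $\alpha n$ clauses, and let $\alpha_s(k)$ be the satisfiability threshold. For large $k$, low degree polynomial algorithms are known to fail far below $\alpha_s(k)$. For $k=3$, message passing heuristics come so close to $\alpha_s(3)\approx 4.2668$ that it has been unclear whether any hard phase exists.

We prove that for every $k\ge3$ there is an interval of densities below $\alpha_s(k)$ on which polynomials of degree $o(n)$, local algorithms, and all other stable algorithms succeed with probability $o(1)$. The obstruction is that on this interval \emph{every} satisfying assignment has at least $0.8n$ frozen variables. Such a statement was previously known only for $k\ge9$. Our proof starts from the recent determination of $\alpha_s(k)$ by Achlioptas and Vorobyev, and analyzes the case of equality in the interpolation bound.
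\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Random $k$-SAT is the standard test case for the average-case complexity of search. An instance consists of $m=\lfloor\alpha n\rfloor$ independent random clauses of length $k$ on $n$ variables. One wants to know up to which clause density $\alpha$ solutions exist, and up to which density they can be found efficiently.

The first question now has a complete answer. Physicists predicted the satisfiability threshold $\alpha_s(k)$ from the Survey Propagation (SP) equations \cite{MPZ02,MMZ06}, and Ding, Sly and Sun \cite{DSS15} proved the prediction for large $k$. Carenini \cite{Car26} proved that the threshold exists for all $k\ge3$. Achlioptas and Vorobyev \cite{AV26a,AV26b} then proved the prediction for all $k\ge 3$. In particular $\alpha_s(3)=4.26678\ldots$.

For large $k$, there is strong evidence that the second question has a different answer. Efficient algorithms reach density about $2^k\log k/k$ \cite{CO10}, where the solution space shatters \cite{AC08}. Bresler and Huang \cite{BH21} showed that low degree polynomials fail within a constant factor of this density. Huang and Sellke \cite{HS25} strengthened the conclusion to success probability $o(1)$ for degree $o(n)$.

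These results say nothing about random $3$-SAT, the case from which the subject grew. Here the evidence is mixed. For $k=2$ there is no gap between existence and search. For $k=3$, SP guided decimation works in experiments up to density about $4.25$, and the extrapolated limit of its backtracking version is numerically indistinguishable from $\alpha_s(3)$ \cite{MPR16}. Rigorous negative results cover only much weaker methods, such as myopic algorithms \cite{AS00}. Does random $3$-SAT have a hard satisfiable phase at all?

We show that it does, for the classes of algorithms studied at large $k$. For every $k\ge3$, low degree polynomials and local algorithms fail on an interval of densities strictly below $\alpha_s(k)$. To our knowledge this is the first such result for $k=3$. Table~\ref{tab:results} compares it with earlier work.

\begin{table}[h]
\centering
\def\arraystretch{1.3}
\begin{tabular}{|c|c|c|}
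\hline
Reference & Property proved below $\alpha_s(k)$ & Clause length\\
\hline\hline
\cite{DMMZ08} & Gap in the distances between solutions & $k\ge8$\\ \hline
\cite{AR09} & Every solution has frozen variables & $k\ge9$\\ \hline
\cite{BH21,HS25} & Low degree hardness at density $O(2^k\log k/k)$ & large $k$\\ \hline\hline
This work & Every solution has frozen variables; low degree hardness & $k\ge3$\\ \hline
\end{tabular}
\caption{Obstructions to search in satisfiable random $k$-SAT.}
\label{tab:results}
\end{table}

\subsection{Algorithmic Hardness from Frozen Variables}

A variable of a solution is frozen if no sequence of small moves among solutions can change it. A long-standing conjecture holds that search becomes hard once all solutions have frozen variables \cite{ZK07,MPR16}. Achlioptas and Ricci-Tersenghi \cite{AR09} proved that such a phase exists for $k\ge9$ and left $k\le8$ open. Molloy and Restrepo \cite{MR13} located the freezing of typical solutions in a class of symmetric problems with large $k$.

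For $k=3$, Maneva, Mossel and Wainwright \cite{MMW07} observed that the solutions found in experiments have empty \emph{cores}, a combinatorial certificate of freezing. This raised the question of whether nonempty cores exist in random $3$-SAT; see \cite{MS08}. On the other hand, exhaustive enumeration on small formulas suggested that all solutions freeze at density about $4.254$ \cite{AZ08}. Our main theorem establishes a completely frozen phase for every $k\ge3$.

We deduce hardness by running the algorithm along a path of correlated formulas. This follows the overlap gap program \cite{GS14,GJW20,BH21}, and in particular the treatment of stable local optima in \cite{HS25}. The main work is the proof of freezing.

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$, and $\Delta(x,x')$ is the fraction of variables on which two assignments differ. The number of clauses of $\Phi$ violated by $x$ is $V(\Phi,x)$. We write $\mu(\phi)$ for the integral of $\phi$ against a measure $\mu$, and $p\oplus p'=1-(1-p)(1-p')$. Logarithms are natural. Throughout, $k\ge3$ is fixed and $n\to\infty$.

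\paragraph{Organization.}
Section~\ref{sec:results} states the results. Section~\ref{sec:sp} records what we use from \cite{AV26a,AV26b} and sketches the proof. Section~\ref{sec:hard} derives hardness from freezing. Section~\ref{sec:frozen} proves freezing, assuming a stability property of the SP fixed point. Section~\ref{sec:stab} proves that property. Section~\ref{sec:disc} discusses open problems.

\section{Results}\label{sec:results}

Let $\Phi_k(n,m)$ be the law of a formula with $m$ independent clauses, each on $k$ distinct uniformly random variables with uniformly random signs. Let $\widehat\Phi_k(n,m)$ be the variant used in \cite{BH21}, in which all $km$ literals are independent and uniform. Theorems~\ref{thm:frozen} and~\ref{thm:hard} and Corollary~\ref{cor:ldp} hold in both models. We always take $m=\lfloor\alpha n\rfloor$.

\subsection{Every Solution is Frozen}

\begin{definition}[Frozen set]
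Fix a formula $\Phi$, an assignment $x$ and a set $B\subseteq[n]$. A clause \emph{supports} $v$ if all its variables lie in $B$, exactly one of its $k$ literals is true under $x$, and this is a literal of $v$. The clause is \emph{exposed} by $M\subseteq B$ if it supports some $v\in M$ and none of its other $k-1$ literals has its variable in $M$. Let $e_B(M)$ be the number of exposed clauses. We say $B$ is \emph{$\eps$-frozen} for $(\Phi,x)$ if
\[
e_B(M)\ge\eps|M|\qquad\text{for all $M\subseteq B$ with $|M|\le\eps n$.}
\]
\end{definition}

Suppose $M$ is the set of variables of $B$ on which $x'$ differs from $x$. Then $x'$ violates every exposed clause, whatever it does outside $B$. Hence
\begin{equation}\label{eq:barrier}
V(\Phi,x')\ge e_B(M).
\end{equation}

\begin{theorem}[Freezing]\label{thm:frozen}
For every $k\ge3$ there is $\eps>0$ such that the following holds for $\alpha\ge\alpha_s(k)-\eps$ and all large $n$, with probability at least $1-e^{-\eps n}$. Every assignment $x$ with $V(\Phi,x)\le\eps n$ has an $\eps$-frozen set of size at least $0.8n$.
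\end{theorem}

The \emph{core} of a solution is obtained by repeatedly erasing any variable that does not provide the only true literal of a clause with no erased variable. A \emph{cluster} is a connected component of the set of solutions, where two solutions are adjacent if they differ in at most $\eps n$ variables.

\begin{corollary}[Cores and clusters]\label{cor:clusters}
Let $k\ge 3$, $\alpha_s(k)-\eps\le\alpha<\alpha_s(k)$ and $\Phi\sim\Phi_k(n,m)$. With high probability, every solution has a core of size at least $0.8n$, every cluster is constant on at least $0.8n$ variables, and there are $e^{\Omega(n)}$ clusters.
\end{corollary}

\subsection{Computational Hardness for Stable Algorithms}

An algorithm is a sequence, indexed by $n$, of maps $\cA(\Phi,U)$ to assignments. Here $U$ is internal randomness independent of $\Phi$.

\begin{definition}[Stable algorithm]
The algorithm $\cA$ is \emph{stable} if there are positive integers $K=o(n)$ such that $\E\,\Delta(\cA(\Phi,U),\cA(\Phi',U))\to0$. Here $\Phi'$ is obtained from $\Phi$ by resampling each clause independently with probability $1/K$.
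\end{definition}

As in \cite{BH21}, we allow the output to be repaired and a few clauses to remain violated. We say that $x$ \emph{$\nu$-solves} $\Phi$ if some assignment $x'$ has $\Delta(x,x')\le\nu$ and $V(\Phi,x')\le\nu n$.

\begin{theorem}[Hardness for stable algorithms]\label{thm:hard}
For every $k\ge3$ there is $\nu>0$ such that for all $\alpha\ge\alpha_s(k)-\nu$ and every stable algorithm $\cA$,
\[
\P[\text{$\cA(\Phi,U)$ $\nu$-solves $\Phi$}]\to0.
\]
\end{theorem}

A map $g(\Phi,U)\in\mathbb R^n$ has \emph{degree $D$} if, for fixed $U$, each coordinate is a sum of terms that each depend on at most $D$ clauses. This includes the degree-$D$ polynomials of \cite{BH21}, and we round as they do. Values at least $1$ are true and values at most $-1$ are false. Other values are errors, which count as disagreements in $\Delta$. We also use their definitions of local and sequential local algorithms.

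\begin{corollary}[Hardness for low degree polynomials and local algorithms]\label{cor:ldp}
After decreasing $\nu=\nu(k)$, the conclusion of Theorem~\ref{thm:hard} holds for:
\begin{enumerate}
\item[(a)] the rounding of any $g$ of degree $D=o(n)$ with $\E\|g\|_2^2=O(n)$;
\item[(b)] local and sequential local algorithms of any fixed radius. These include Belief and Survey Propagation guided decimation in random order, with any fixed number of message passing rounds.
\end{enumerate}
\end{corollary}

The width $\nu$ of the hard interval does not depend on the degree or the radius. Our proof does not give a numerical value for $\eps$ or $\nu$.

\section{Survey Propagation and Sketch of Main Ideas}\label{sec:sp}

\subsection{The Fixed Point at the Threshold}

Put $d=k\alpha/2$. Let $\mu$ be a law on $[0,1)$, whose samples $\eta,\eta_1,\eta_2,\ldots$ we call \emph{surveys}. Give a literal and its negation independent $\Pois(d)$ numbers of clauses. Each clause carries $k-1$ independent surveys, whose product $p$ is its \emph{strength}. We think of $p$ as the probability that the clause \emph{requests} its literal to be true. Let $\pi_+$ and $\pi_-$ be the products of $1-p$ over the clauses of the literal and of its negation, and set
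\[
z=\pi_++\pi_--\pi_+\pi_-,\qquad
(u,w,f)=\frac1z\big(\pi_+(1-\pi_-),\ (1-\pi_+)\pi_-,\ \pi_+\pi_-\big).
\]
Thus $z$ is the probability that the requests do not conflict. Given this, $u,w,f$ are the probabilities that the literal is forced false, forced true, or free. The \emph{SP map} sends $\mu$ to the common law of $u$ and $w$. The \emph{complexity} is
\[
\Sigma=\E\log z-(k-1)\alpha\,\E\log(1-\eta_1\cdots\eta_k).
\]
We use the following theorem as a black box. It combines \cite[Theorem 2 and Table 1]{AV26a} with \cite[Theorems 1.1 and 1.2]{AV26b}.

\begin{theorem}[Achlioptas and Vorobyev]\label{thm:av}
For every $k\ge3$ there is $\alpha_s(k)$ such that $\Phi_k(n,\lfloor\alpha n\rfloor)$ is with high probability satisfiable for $\alpha<\alpha_s(k)$ and unsatisfiable for $\alpha>\alpha_s(k)$. At $\alpha=\alpha_s(k)$ the following hold.
\begin{enumerate}
\item[(a)] $\E\min_xV(\Phi,x)=o(n)$.
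\item[(b)] The iterates of the SP map from $\delta_{1/2}$ converge weakly to a fixed point $\mu\ne\delta_0$ on $[0,1)$, with $\E|\log(1-\eta)|<\infty$ and $\Sigma=0$.
\end{enumerate}
Moreover $4.26678<\alpha_s(3)<4.26679$, $\alpha_s(4)>9.932$, and $\alpha_s(k)\ge2^k\log2-2$ for $k\ge4$.
\end{theorem}

Part (a) also holds with independent literals and a $\Pois(\alpha n)$ number of clauses, since the models can be coupled to differ in $o(n)$ clauses in expectation. From now on $\mu$ is this fixed point, $d=k\alpha_s(k)/2$, and
\[
a_r=\E\eta^r,\qquad \omega_r=d\,a_r^{k-1}.
\]
Note that $\E f=1-2a_1$. Adding requests with probability $P$ at the literal and $Q$ at its negation multiplies $z$ by
\begin{equation}\label{eq:psi}
\psi(P,Q)=1-Pu-Qw-PQf=(1-Pu)(1-Qw_P)=(1-Qw)(1-Pu_Q),
\end{equation}
where $w_P=(w+Pf)/(1-Pu)$ and $u_Q=(u+Qf)/(1-Qw)$. Here $w_P$ is the new value of $w$ after adding only the first request.

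Let $\theta$ be a product of $k-2$ surveys, independent of $(u,w,f)$. For bounded measurable $\phi$ on $[0,1]$, define
\begin{equation}\label{eq:T}
\cT\phi(\eta)=d(k-1)\,\E\left[\frac{\theta f}{1-\eta\theta u}\,\phi(w_{\eta\theta})\right],
\qquad \lambda=\lim_{L\to\infty}\|\cT^L1\|_\infty^{1/L}.
\end{equation}
This operator counts chains of variables in which each is held in place only by the previous one. It is the ``bug propagation'' operator of \cite{MPR04,MMZ06}. For $k=3$, their numerics place its instability at density about $4.15$, not far below the threshold.

\begin{proposition}[Strict stability]\label{prop:stab}
For every $k\ge3$ we have $\lambda<1$, $a_1>0.403$ and $\E(1-\eta)^{-1}<\infty$.
\end{proposition}

\subsection{Our Contributions}

Earlier proofs of freezing and of overlap gaps use first moment bounds. For $k=3$ these are far too lossy, because the predicted frozen phase has width only about $0.01$. We work instead with the interpolation bound \cite{FL03,PT04}, which Theorem~\ref{thm:av} shows to be tight.

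\paragraph{Interpolating only the unfrozen assignments.}
Adding a clause can only make an assignment more frozen. So the interpolation remains valid when it is restricted to unfrozen assignments. If these survive up to $\alpha_s(k)$, the restricted bound is also tight and its remainder vanishes. We deduce that the variables on which the surviving assignments agree have the local structure predicted by SP. The restriction is what gives a statement about all solutions.

\paragraph{From local structure to a barrier.}
Suppose a small set of these variables can be flipped cheaply. Small sets in a random formula are sparse, so the set consists mostly of long chains. These chains join into many long paths with few branch points. When $\lambda<1$, the SP structure has too few such paths.

\paragraph{Strict stability from tightness.}
For $k\ge4$ we prove $\lambda<1$ directly. For $k=3$ the margin is too small for that argument. We use that no two-level interpolation can improve a tight bound. Expanding this constraint to second order gives $\lambda\le1$, and the third order term rules out $\lambda=1$. A stability condition and an information inequality of this kind are among the inputs verified, with computer assistance, in \cite{AV26b}. We derive what we need from Theorem~\ref{thm:av} alone. The remaining numerical work is a few evaluations of $\exp$ and $\log$.

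\section{Proof of Impossibility for Stable Algorithms}\label{sec:hard}

This section assumes Theorem~\ref{thm:frozen}. Let $g=\sum_{S\subseteq[m]}g_S$ be the Efron--Stein decomposition of a vector-valued function of the clauses. If $\Phi'$ resamples each clause in $I\subseteq[m]$ with probability $1/K$, then
\begin{equation}\label{eq:es}
\E\|g(\Phi)-g(\Phi')\|_2^2=2\sum_S\left(1-(1-1/K)^{|S\cap I|}\right)\E\|g_S\|_2^2 .
\end{equation}
This is increasing in $I$. So a stable algorithm remains stable when only some of the clauses may be resampled.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Take $\eps$ from Theorem~\ref{thm:frozen}, and let $\nu$ be small in terms of $k$ and $\eps$. Let $\Psi$ consist of the first $\lfloor(\alpha_s(k)-\eps)n\rfloor$ clauses. The remaining \emph{tail} has at least $\eps n/2$ clauses. Define $\Phi^0=\Phi,\Phi^1,\ldots,\Phi^K$ by resampling each tail clause with probability $1/K$ at each step. This is a stationary reversible Markov chain that never changes $\Psi$. Run $\cA$ on every $\Phi^j$ with the same $U$.

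Suppose the success probability is at least $p>0$ along a subsequence. Call a step \emph{good} if $\cA$ succeeds at both ends and its two outputs are within distance $\nu$. The transition operator is positive semidefinite, so both ends succeed with probability at least $p^2$. By stability, a step is good with probability at least $p^2-o(1)$.

The Blakley--Roy inequality \cite{BR65} states that $v^\top W^Kv\ge(v^\top Wv)^K$ for a symmetric matrix $W$ and a unit vector $v$ with nonnegative entries. Fix $U$, let $W$ be the transition matrix restricted to good steps, and let $v$ be constant. Then average over $U$ by Jensen's inequality. This gives, as in \cite{HS25},
\begin{equation}\label{eq:allgood}
\P[\text{all $K$ steps are good}]\ge(p^2-o(1))^K=e^{-o(n)}.
\end{equation}

Suppose all steps are good and $\Psi$ satisfies Theorem~\ref{thm:frozen}. Let $x^j$ be a repaired output for $\Phi^j$, chosen as a function of $(\Phi^j,U)$. Let $B$ be a frozen set for $(\Psi,x^0)$, and let $M_j\subseteq B$ be where $x^j$ differs from $x^0$. Then $|M_{j+1}|\le|M_j|+3\nu n$. By \eqref{eq:barrier}, $|M_j|\le\eps n$ implies $|M_j|\le\nu n/\eps$. For small $\nu$, induction gives $|M_K|\le\nu n/\eps$.

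Now condition on $(\Phi^0,U)$ and fix $M\subseteq B$ with $|M|\le\nu n/\eps$. Independently for each tail clause of $\Phi^K$, with probability at least $3^{-k}/2$ it has been resampled, lies in $B\setminus M$, and is violated by $x^0$. For small $\nu$, the chance that there are at most $\nu n$ such clauses is at most $e^{-cn}$, where $c=c(k,\eps)>0$. There are at most $e^{cn/2}$ choices of $M$. For $M=M_K$, every such clause is violated by $x^K$. So all steps are good with probability at most $e^{-\eps n}+e^{-cn/2}$, contradicting \eqref{eq:allgood}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ldp}]
(a) Let $\cA_i=\mathrm{sign}(g_i-U_i)$, with the $U_i$ independent and uniform on $(-1,1)$. This agrees with the rounding of $g$ wherever that is not an error, so $\cA$ succeeds whenever the rounding does. By \eqref{eq:es}, $\E\|g(\Phi)-g(\Phi')\|_2^2=O(nD/K)$. Hence the expected distance between the outputs of $\cA$ is $O(\sqrt{D/K})$. Take $K=\lceil\sqrt{(D+1)n}\rceil$.

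(b) An output bit of a local algorithm changes only if its neighborhood in $\Phi$ or $\Phi'$ contains a resampled clause. This has probability $O(1/K)$, so we may take $K=\lceil\sqrt n\rceil$. By \cite[Section 8]{BH21}, a sequential local algorithm is with high probability within distance $\nu/2$ of a local algorithm.
\end{proof}

\section{Proof of Presence of Frozen Variables}\label{sec:frozen}

This section proves Theorem~\ref{thm:frozen} assuming Proposition~\ref{prop:stab}. From here on $\alpha=\alpha_s(k)$ and literals are independent, except in the proof of Corollary~\ref{cor:clusters}.

\subsection{Proof Outline}

Let $\delta\in(0,0.003)$ be a constant depending on $k$, chosen in Subsection~\ref{subsec:complete}. Define
\[
R(\Phi,x)=\max_{|B|\ge(2a_1-\delta)n}\ \min_{\substack{M\subseteq B\\ \delta n\le|M|\le2\delta n}}e_B(M),
\qquad G(\Phi)=\min_x\,[V(\Phi,x)+R(\Phi,x)].
\]
Adding a clause increases each of $R$ and $G$ by $0$ or $1$. Also, $R$ vanishes on the empty formula, and it does not depend on the values of variables that occur in no clause.

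\begin{proposition}\label{prop:G}
If $\Phi$ has $\Pois(\alpha n)$ clauses, then $\liminf_n\E G(\Phi)/n>0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:frozen}]
By Proposition~\ref{prop:G} and McDiarmid's inequality, there is $\eps_1>0$ such that $G>2\eps_1n$ with probability $1-e^{-\Omega(n)}$ at density $\alpha-\eps_1$. By monotonicity the same bound holds at larger densities. It also holds for $\Phi_k(n,m)$, which is $\widehat\Phi_k(n,m)$ conditioned on an event of probability $\Omega(1)$.

On this event, let $V(\Phi,x)\le\eps_1n$. Then $R(\Phi,x)>\eps_1n$; let $B_0$ attain the maximum. Put $c=\eps_1/(2\delta)$. Let $M_0$ be a largest subset of $B_0$ with $|M_0|\le2\delta n$ and $e_{B_0}(M_0)\le c|M_0|$. By the choice of $B_0$, we have $|M_0|<\delta n$. So $B=B_0\setminus M_0$ has size at least $(2a_1-2\delta)n\ge0.8n$. For nonempty $M\subseteq B$ with $|M|\le\delta n$, maximality gives
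\[
c|M_0|+c|M|<e_{B_0}(M_0\cup M)\le e_{B_0}(M_0)+e_B(M).
\]
Hence $e_B(M)>c|M|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clusters}]
Let $B$ be a frozen set of a solution $x$. Taking $|M|=1$ shows that every variable of $B$ is supported by a clause inside $B$. So no variable of $B$ is ever erased. By \eqref{eq:barrier}, a solution adjacent to one that agrees with $x$ on $B$ also agrees with $x$ on $B$. So the cluster of $x$ is constant on $B$.

Now add $\Theta(n)$ fresh clauses, staying below $\alpha_s(k)$. Each one kills a given cluster with probability at least $3^{-k}$, so the cluster survives with probability $e^{-\Omega(n)}$. The enlarged formula is satisfiable with high probability, so there were $e^{\Omega(n)}$ clusters.
\end{proof}

For the rest of this section, suppose for contradiction that $\E G=o(n)$ along a subsequence. All limits are taken along it.

\subsection{The Restricted Interpolation}\label{subsec:interp}

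Choose $y\to\infty$ with $y\,\E G=o(n)$, and put $q=1-e^{-y}$. Let $\Sigma_q$ be the complexity with every strength $p$ replaced by $qp$, and $\eta_1\cdots\eta_k$ replaced by $q\eta_1\cdots\eta_k$. By monotone convergence $\Sigma_q\to\Sigma=0$. Set
\[
\zeta=|\Sigma_q|+\frac{y\,\E G+1}{n}\to0,\qquad\beta=\sqrt\zeta.
\]

\begin{definition}[Restricted system]
For $t\in[0,1]$, the \emph{disorder} consists of a formula $\Phi$ with $\Pois(t\alpha n)$ clauses and of $\Pois((1-t)k\alpha n)$ \emph{warnings}. A warning is a unit clause on a uniformly random literal. Its strength $p$ is a product of $k-1$ independent surveys.

Given the disorder, a \emph{state} is drawn as follows, with all choices independent. Each clause is \emph{active} with probability $q$, and each warning with probability $qp$. A budget $s\in\{0,1,\ldots\}$ is drawn with $\P[s\ge j]=e^{-\beta j}$. Put
\[
\Omega=\{x:\ x\text{ satisfies all active clauses and warnings, and }R(\Phi,x)\le s\}.
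\]
Let $Z>0$ be the probability over the state that $\Omega\ne\emptyset$. The \emph{Gibbs measure} $\la\cdot\ra$ is the law of the state conditioned on this event.
\end{definition}

A literal $\ell$ is \emph{blocked}, written $b(\ell)=1$, if it is false throughout $\Omega$; otherwise $b(\ell)=0$. For independent Gibbs samples $b^1,b^2,\ldots$ put
\[
Q_r=\frac1{2n}\sum_\ell b^1(\ell)\cdots b^r(\ell).
\]

\begin{lemma}\label{lem:sumrule}
There is $t=t_n\to1$ with $(1-t)n\to\infty$ at which $\E\la s\ra=o(n)$ and $\E\la(Q_r-a_r)^2\ra\to0$ for every $r\ge1$.
\end{lemma}

\begin{proof}
Adding a warning at $\ell$ multiplies $Z$ by exactly $1-qp\la b(\ell)\ra$. Adding a clause $(\ell_1,\ldots,\ell_k)$ multiplies $Z$ by at most $1-q\la\prod_jb(\ell_j)\ra$, because $R$ can only increase. Both factors are at least $e^{-y-\beta}$. Put
\[
\varphi(t)=\frac1n\E\log Z-(1-t)(k-1)\alpha\,\E\log(1-q\eta_1\cdots\eta_k).
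\]
Differentiate in the Poisson means and expand the logarithms. This gives
\begin{equation}\label{eq:sumrule}
-\varphi'(t)\ge\alpha\sum_{r\ge1}\frac{q^r}r\,\E\big\la Q_r^k-kQ_ra_r^{k-1}+(k-1)a_r^k\big\ra
\ge\alpha\sum_{r\ge1}\frac{q^r}r\,a_r^{k-2}\,\E\la(Q_r-a_r)^2\ra .
\end{equation}
At $t=0$ we have $R=0$ and the variables decouple, so $\varphi(0)=\Sigma_q$. At $t=1$, take $x$ attaining $G$. It lies in $\Omega$ if the clauses it violates are inactive and $s\ge R(\Phi,x)$. So $\varphi(1)\ge-y\,\E G/n$. Thus $\varphi$ decreases by at most $\zeta$ in total, and some $t\in[1-2\sqrt\zeta,1-\sqrt\zeta]$ has $-\varphi'(t)\le\sqrt\zeta$. Since $a_r>0$, this proves the claim about $Q_r$.

Let $Z_\infty$ and $\varphi_\infty$ be defined with $s=\infty$. Then \eqref{eq:sumrule} also holds for $\varphi_\infty$, so $\varphi_\infty(t)-\varphi(t)\le\varphi(0)-\varphi(1)\le\zeta$. The unconditioned mean of $e^{\beta s/2}$ is at most $2$, so $\la e^{\beta s/2}\ra\le2Z_\infty/Z$. By Jensen's inequality, $\E\la s\ra\le\frac2\beta(\log2+\zeta n)=o(n)$.
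\end{proof}

Fix this $t$. Probabilities now refer to drawing the disorder and then a state from the Gibbs measure. Let $B$ be the set of variables that are constant on $\Omega$. Then $|B|=2nQ_1=(2a_1+o(1))n$ with high probability. Supports are taken with respect to $B$ and these constant values.

\subsection{The Local Structure of the Blocked Literals}

\begin{lemma}\label{lem:boundary}
Fix $J$, and let $\ell_1,\ldots,\ell_J$ be uniformly random literals, independent of each other and of the system.
\begin{enumerate}
\item[(a)] The vector $(\la\prod_{j\in S}b(\ell_j)\ra)_{S\subseteq[J]}$ converges in law to $(\prod_{j\in S}\eta_j)_{S\subseteq[J]}$.
\item[(b)] With high probability, some $x\in\Omega$ with $R(\Phi,x)\le s-J$ makes every unblocked $\ell_j$ true.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take $S_1,\ldots,S_N\subseteq[J]$, and let $r_j$ be the number of these sets containing $j$. Write the corresponding mixed moment using $N$ independent Gibbs samples. Averaging over $\ell_j$ gives a factor distributed as $Q_{r_j}$. By Lemma~\ref{lem:sumrule} the moment tends to $\prod_ja_{r_j}$, which is the mixed moment of the limit.

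(b) We first ignore the condition on $R$. Let $\Omega_S$ be the set of $x\in\Omega$ that make $\ell_j$ true for all $j\in S$. Enlarge the system by warnings at $\ell_1,\ldots,\ell_J$, with fresh strengths $p_j$. Since $(1-t)n\to\infty$, this changes the law of the disorder by $o(1)$ in total variation. So the enlarged system also has $(2a_1+o(1))n$ blocked literals with high probability.

Consider an old state with $\Omega_S\ne\emptyset$, extended by activating exactly the new warnings in $S$. Its new Gibbs weight is at least its old weight times $\prod_{j\in S}qp_j\prod_{j\notin S}(1-qp_j)$. This factor is independent of the old system and of the literals, and its mean is bounded away from $0$. Hence, with high probability, each nonempty $\Omega_S$ has $(2a_1+o(1))n$ blocked literals. These include all literals blocked in $\Omega$, so only $o(n)$ of them are new.

Now reveal $\ell_1,\ldots,\ell_J$ in order, and impose each one that is unblocked in $\Omega$. The set becomes empty only if the next literal is one of the $o(n)$ newly blocked literals. This has probability $o(1)$.

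Finally, let $\Omega^-\subseteq\Omega$ be defined with budget $s-J$. Under the Gibbs measure, the excess of $s$ over its least feasible value is geometric and independent of the active set. So $\Omega^-\ne\emptyset$ with probability $e^{-\beta J}\to1$, and given this, $\Omega^-$ has the law of $\Omega$. Thus the previous paragraph applies to $\Omega^-$. Comparing counts again, only $o(n)$ literals are blocked in $\Omega^-$ but not in $\Omega$. This proves (b).
\end{proof}

A \emph{gadget} is a tree-shaped formula on \emph{inner} variables and \emph{boundary} literals. Each boundary variable occurs once, and each clause contains a boundary literal. Its \emph{tree model} is defined as follows. Draw an independent survey for each boundary literal. Block each boundary literal independently with that probability. Condition on the gadget being satisfiable when the blocked boundary literals are false and the others are true; the surveys are not reweighted. An inner literal is blocked if it is false in all such solutions.

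\begin{lemma}\label{lem:gadget}
Fix a gadget. Condition the disorder on its inner variables occurring in no clause or warning. Then add the gadget's clauses, with boundary literals chosen uniformly from those of the other variables. In the resulting system, the joint law of $b$ on the inner and boundary literals converges to that of the tree model.
\end{lemma}

\begin{proof}
Call the system before the addition the cavity system. The conditioning has probability $\Omega(1)$. So the conclusion of Lemma~\ref{lem:sumrule}, and both parts of Lemma~\ref{lem:boundary}, hold in the cavity system for the $J$ boundary literals. Draw a cavity Gibbs state, and activate each new clause with probability $q\to1$. The new Gibbs measure is this law conditioned on the new $\Omega$ being nonempty.

With high probability all new clauses are active and the assignment $x$ of Lemma~\ref{lem:boundary}(b) exists. Every member of the new $\Omega$ satisfies the gadget and makes the cavity-blocked boundary literals false. Conversely, take inner values that solve the gadget when the other boundary literals are true, and substitute them into $x$. The result lies in the new $\Omega$, since the cavity value of $R$ ignores the inner variables and the gadget has at most $J$ clauses.

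So the nonemptiness of the new $\Omega$, and its blocked literals on the gadget, are determined by the cavity-blocked boundary literals as in the tree model. Lemma~\ref{lem:boundary}(a) gives their limiting conditional law. The limiting probability of the conditioning event is at least $\prod_j(1-\eta_j)>0$. So the conditioned probabilities also converge in law, and hence in mean.
\end{proof}

With high probability, a given variable carries no warning and its clauses form a gadget with one inner variable. In that tree model, the variable is constant only if it has a support. Hence
\begin{equation}\label{eq:supported}
\text{with high probability, all but $o(n)$ variables of $B$ have a support.}
\end{equation}

A \emph{path} of length $L$ consists of distinct variables $v_0,\ldots,v_L$ and distinct clauses $c_1,\ldots,c_L$, with specified occurrences of $v_{j-1}$ and $v_j$ in $c_j$. An index $1\le j<L$ is a \emph{link} if
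\begin{enumerate}
\item[(i)] $v_j$ has opposite signs in $c_j$ and $c_{j+1}$;
\item[(ii)] the other $k-2$ literals of $c_j$ are blocked;
\item[(iii)] no clause off the path supports $v_j$.
\end{enumerate}
The path is \emph{$\gamma$-thin} if at most $\gamma L$ indices in $[L]$ are not links.

\begin{lemma}\label{lem:paths}
There is $\gamma=\gamma(k)>0$ such that, for every sufficiently large fixed $L$, the expected number of $\gamma$-thin paths of length $L$ is at most $(e^{-\gamma L}+o(1))n$.
\end{lemma}

\begin{proof}
The expected number of paths is $(1+o(1))(2d(k-1))^Ln$. By the Mecke formula for Poisson processes, it suffices to add one path with uniform signs and bound the chance that every $j$ in a given set $I\subseteq[L-1]$ is a link. With high probability, the clauses meeting $v_1,\ldots,v_L$ form a gadget and these variables carry no warnings. So we may work in the tree model.

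In the limit, the off-path clauses at $v_j$ give independent copies $(z_j,u_j,w_j,f_j)$ of $(z,u,w,f)$, taken relative to the literal of $v_j$ in $c_j$. Let $\theta_j$ be the product of the $k-2$ side surveys of $c_j$. Propagate requests from $v_0$ towards $v_L$. Let $\xi_j$ be the probability that this forces the literal of $v_j$ in $c_{j+1}$ to be false, given no conflict so far. Then $c_j$ makes a request with probability $p_j=\xi_{j-1}\theta_j$, and (i) implies $\xi_j=(w_j+p_jf_j)/(1-p_ju_j)$.

Given the surveys, the gadget is satisfiable with probability $\prod_jz_j(1-p_ju_j)$. Conditions (ii) and (iii) require that the side literals of $c_j$ are blocked and that no off-path clause makes a request at $v_j$. Before conditioning this has probability $\theta_jf_jz_j$. For $j\notin I$, the off-path requests must not conflict, which has probability $z_j$. So the conditional probability is at most
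\[
\prod_{j\in I}\frac{\theta_jf_j}{1-p_ju_j}\ \prod_{j\notin I}\frac1{1-u_j}.
\]
Now average from $j=L$ down to $j=1$, including the factor $2d(k-1)$ per step and the probability $1/2$ of (i). Each $j\in I$ applies $\cT$. Each $j\notin I$ costs at most $2d(k-1)\E(1-\eta)^{-1}$ in sup norm. Fix $\lambda'\in(\lambda,1)$. Since $I$ consists of at most $L-|I|$ runs, the total is at most $C^{L-|I|}(\lambda')^{|I|}$ for some $C=C(k)$. Finally,
\[
\sum_{i\le\gamma L}\binom Li C^i(\lambda')^{L-i}\le e^{-\gamma L}
\]
for small $\gamma$ and large $L$.
\end{proof}

\subsection{Completing the Proof of Freezing}\label{subsec:complete}

Put $\gamma_0=\gamma/20$. Call a set $S$ of variables \emph{dense} if more than $(1+\gamma_0)|S|$ clauses have at least two occurrences of variables in $S$. The expected number of dense sets of size $i$ is at most $(C(i/n)^{\gamma_0})^i$, for some $C=C(k)$. We choose $\delta$ so small that, with high probability, no set of size at most $2\delta n$ is dense.

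\begin{proof}[Proof of Proposition~\ref{prop:G}]
With high probability $|B|\ge(2a_1-\delta)n$, while $R(\Phi,x)\le s=o(n)$ for $x\in\Omega$. So there is $M\subseteq B$ with $\delta n\le|M|\le2\delta n$ and $e_B(M)=o(n)$.

Define a directed multigraph $H$ on $M$. For each unexposed clause supporting some $v\in M$, choose another occurrence in it of a variable $v'\in M$, and draw an arc $v'\to v$. Call $v\in M$ \emph{exceptional} if it has no support or has an exposed support. By \eqref{eq:supported}, there are $o(n)$ exceptional vertices. Every other vertex has in-degree equal to its number of supports, which is at least $1$. We will use that, for fixed $L$, only $o(n)$ variables and clauses lie within distance $L$ of a cycle of length at most $L$.

\emph{Step 1: $H$ has many more arcs than vertices.}
Let $S$ be the set of vertices that are exceptional or have in-degree at least $2$. Choose $L_1$ large, with $10e^{-\gamma L_1}\le\delta/3$. From $v\in M$, follow arcs backwards for $L_1$ steps. Either we meet $S$, or we close a short cycle, or we trace a thin path ending at $v$. By Lemma~\ref{lem:paths}, with probability at least $0.9-o(1)$ the first case holds for at least $\delta n/2$ vertices.

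Let $N(v)$ be the number of variables within $L_1$ steps of $v$ in $\Phi$. Then $\sum_vN(v)^2\le C(L_1)n$ with probability at least $0.9$. On these two events, the Cauchy--Schwarz inequality gives $|S|\ge2cn$, for some $c>0$ depending only on $k$. Therefore $H$ has at least $|M|+cn$ arcs.

\emph{Step 2: $H$ has many thin paths.}
Repeatedly delete non-exceptional vertices of total degree $1$. Such a vertex has one incoming arc and no outgoing arc. Let the remaining graph $H'$ have $n'$ vertices and $m'$ arcs. Deletion preserves the excess of arcs over vertices, and distinct arcs come from distinct clauses. Hence
\[
cn\le m'-n'\le\gamma_0n'.
\]
Every non-exceptional vertex of $H'$ keeps all its incoming arcs and has total degree at least $2$.

Call a vertex of $H'$ \emph{regular} if it is non-exceptional and has in-degree and out-degree $1$. Since $\sum_v(\deg v-2)\le2\gamma_0n'$, the vertices of degree at least $3$ have total degree at most $6\gamma_0n'+o(n)$. At most $\gamma_0n'+o(n)$ vertices have in-degree at least $2$. So the irregular vertices carry at most a $5\gamma_0$ fraction of the $2m'$ half-edges.

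Ignore directions, and run a non-backtracking random walk of length $L_2$ on $H'$, reflecting at vertices of degree $1$. Start from a uniformly random oriented edge; this law is stationary. By Markov's inequality, with probability at least $1/2$ the walk makes at most $10\gamma_0L_2=\gamma L_2/2$ arrivals at irregular vertices. It reflects or closes a cycle with probability $o(1)$. Otherwise it is a path, and every regular interior vertex gives a link. So for large $L_2$, at least $(1-o(1))m'\ge cn/2$ oriented edges begin a thin path.

Choose $L_2$ with $10e^{-\gamma L_2}<c/2$. By Lemma~\ref{lem:paths}, there are that many thin paths with probability at most $0.1+o(1)$. We have produced them with probability at least $0.8-o(1)$, a contradiction.
\end{proof}

\section{Stability of Survey Propagation}\label{sec:stab}

This section proves Proposition~\ref{prop:stab}.

\subsection{General Bounds and the Case $k\ge4$}

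\begin{lemma}
We have $\E(1-\eta)^{-1}<\infty$.
\end{lemma}

\begin{proof}
Let $Y=-\log\pi_+$, a Poisson sum of terms $Y'=-\log(1-p)$. Since $1-w\ge\pi_+$, it suffices to show $\E e^Y<\infty$. Also $p$ is at most each of two independent surveys, so $\P[Y'>v]\le\P[Y>v]^2$. Put $m_T=\E e^{c\min(Y,T)}$. Splitting the tail integral for $\E e^{c\min(Y',T)}$ at $v_0$ gives
\[
\log m_T\le d\left(\E e^{c\min(Y',T)}-1\right)\le d(e^{cv_0}-1)+d\,\P[Y>v_0]\,m_T .
\]
Choose $v_0$ large and then $c>0$ small, so that the right side is at most $0.1+0.1m_T$. This excludes $m_T=2$. Since $m_0=1$ and $m_T$ is continuous in $T$, we get $\E e^{cY}\le2$. The tail inequality now gives $\E e^{c'Y'}<\infty$, and hence $\E e^{c'Y}<\infty$, for all $c'<2c$. Iterating proves the claim.
\end{proof}

Let $\tau(d\eta)=\eta\,\mu(d\eta)/a_1$ be the size-biased survey law, and let $\tilde\theta$ be a product of $k-2$ independent samples from $\tau$. Then \eqref{eq:T} reads
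\[
\cT\phi(\eta)=\kappa\,\E\left[\frac f{1-pu}\phi(w_p)\right],\qquad p=\eta\tilde\theta,\qquad\kappa=\frac{(k-1)\omega_1}{a_1}.
\]
Let $\cC$ be the cone of bounded functions on $[0,1]$ given by power series with nonnegative coefficients. Put
\[
c_i=(k-1)e^{-\omega_1}\frac{\omega_i}{1-e^{-\omega_i}}\qquad(i=1,2),
\]
so that $c_2\le c_1=(k-1)\omega_1/(e^{\omega_1}-1)$.

\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item[(a)] There is $C$ with $C^{-1}\lambda^L\le\cT^L1\le C\lambda^L$ on $[0,1]$ for all $L$. Also $\lambda\ge\kappa(1-2a_1)$.
\item[(b)] $\cT$ preserves $\cC$, and for $\phi\in\cC$,
\begin{equation}\label{eq:cone}
\tau(\phi)\ge\frac{\cT\phi(0)}{c_1}+\frac{\tau(\cT\phi)-\cT\phi(0)}{c_2}.
\end{equation}
In particular $\lambda\le c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $v\in[0,1)$ let $\phi_v(\eta)=1/(1-v\eta)$. By \eqref{eq:psi},
\[
\cT\phi_v(\eta)=\kappa\,\E\left[\frac f{1-vw}\cdot\frac1{1-\eta\tilde\theta u_v}\right].
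\]
This is a positive mixture of the functions $\phi_{v'}$. Its value at $1$ is at most $C=\E(1-\tilde\theta)^{-1}$ times its value at $0$. Since $1=\phi_0$, each $\cT^L1$ is increasing and $\cT^L1(1)\le C\,\cT^L1(0)$. The sequence $\cT^L1(1)$ is submultiplicative and $\cT^L1(0)$ is supermultiplicative. So $\cT^L1(0)\le\lambda^L\le\cT^L1(1)$. Finally, $\cT1(0)=\kappa(1-2a_1)$.

(b) Define $g\in\cC$ by
\[
g(v)=\E\left[\frac{\pi_-}{1-v(1-\pi_-)}\ \phi\left(\frac{v\pi_-}{1-v(1-\pi_-)}\right)\right].
\]
Then $\cT\phi(\eta)=\kappa\,\E[\pi_+\,g(1-\pi_++p\pi_+)]$, which lies in $\cC$. Also $a_1\tau(\phi)=\E[w\phi(w)]=\E[(1-\pi_+)g(1-\pi_+)]$.

Mark each clause in $\pi_+$ with probability equal to its strength. There are $\Pois(\omega_1)$ marked clauses. Their strengths $p_1,p_2,\ldots$ are independent products of $k-1$ samples from $\tau$, with mean $\bar p=\omega_2/\omega_1$. They are independent of the product $\pi_0$ of $1-p$ over the unmarked clauses. The factor $\pi_+$ is the probability that no clause is marked. So with $g_N=\E g(1-\pi_0\prod_{i\le N}(1-p_i))$,
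\[
\cT\phi(0)=\kappa e^{-\omega_1}g_0,\qquad\tau(\cT\phi)=\kappa e^{-\omega_1}g_1,\qquad
a_1\tau(\phi)=e^{-\omega_1}\sum_{N\ge1}\frac{\omega_1^N}{N!}g_N .
\]
We claim $g_{N+1}-g_N\ge(1-\bar p)(g_N-g_{N-1})$. It suffices to treat $g(v)=v^r$. Let each clause hit each of $r$ points independently, with probability equal to its strength. Then $g_N-g_{N-1}$ is the probability that the points missed by the earlier clauses form a nonempty set, all of which is hit by the last clause. Insert one more clause before the last. With probability $1-\bar p$ it misses the first point of this set, and then the event persists. This proves the claim.

Hence $g_N\ge g_0+(g_1-g_0)(1-(1-\bar p)^N)/\bar p$, and summing over $N$ gives \eqref{eq:cone}. It follows that $\tau(\cT^L1)\le c_1^L$, so $\lambda\le c_1$ by (a).
\end{proof}

The free probability $f$ is concave in each of $\pi_+$ and $\pi_-$. So if these are independent with a common mean $v$, then
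\begin{equation}\label{eq:jensen}
\E f\le v/(2-v).
\end{equation}

\begin{lemma}\label{lem:k4}
For $k=3$ we have $a_1\ge0.36$. For $k\ge4$ we have $a_1\ge0.46$ and $\lambda<1$.
\end{lemma}

\begin{proof}
Suppose the input of the SP map has mean at least $a$, and let $\omega\le da^{k-1}$. Then $\E\pi_\pm\le e^{-\omega}$. By \eqref{eq:jensen}, the output has mean at least $\frac12\left(1-\frac1{2e^\omega-1}\right)$. If this is at least $a$, then all iterates from $\delta_{1/2}$ have mean at least $a$, and so $a_1\ge a$ and $\omega_1\ge\omega$. The bounds in Theorem~\ref{thm:av} allow the choices
\[
(a,\omega)=(0.36,\,0.829)\ \ (k=3),\qquad(0.46,\,1.933)\ \ (k=4),\qquad\left(\tfrac12-\tfrac1{10(k-1)},\,\tfrac k2\right)\ \ (k\ge5).
\]
For $k\ge5$ this uses $da^{k-1}\ge0.8k(\log2-2^{1-k})\ge k/2$ and $2e^{k/2}-1\ge5(k-1)$. For $k=4$ we get $c_1\le3(1.933)/(e^{1.933}-1)<0.99$. For $k\ge5$ we get $c_1\le\binom k2/(e^{k/2}-1)<0.9$.
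\end{proof}

It remains to prove $\lambda<1$ for $k=3$. Here $d=3\alpha/2\in(6.4001,6.4002)$ and $\kappa=2da_1$. The function $2da(1-2a)$ exceeds $1$ on $[0.36,0.403]$. So Lemma~\ref{lem:cone}(a) gives
\begin{equation}\label{eq:a1}
\lambda\le1\quad\Longrightarrow\quad a_1>0.403\ \text{ and }\ \omega_1>1.039 .
\end{equation}
For the rest of this section, let $k=3$ and suppose for contradiction that $\lambda\ge1$.

\subsection{An Information Inequality}

Attach to each survey $\eta$ an independent random variable $X\in[0,1]$, drawn from a fixed kernel with $\E[X\mid\eta]=\eta$. Let $\tilde z$ be $z$ computed with the $X$'s in place of the surveys. Let $\E'$ average over the $X$'s only, so $\E'\tilde z=z$. Put $\Lambda(v)=v\log v$.

\begin{lemma}\label{lem:info}
For every such kernel,
\[
\cF:=\E\,\frac{\E'\Lambda(\tilde z)}z-2\alpha\,\E\,\frac{\E'\Lambda(1-X_1X_2X_3)}{1-\eta_1\eta_2\eta_3}\le0 .
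\]
\end{lemma}

\begin{proof}
This is a two-level interpolation as in \cite{PT04}. Fix $q,\rho\in(0,1)$. Take the system of Subsection~\ref{subsec:interp} with $s=\infty$, and let a warning be active with probability $qX_1X_2$. Let $Z$ be the probability that $\Omega\neq\emptyset$, given the disorder and the $X$'s. We interpolate $\frac1n\E\log\E'Z^\rho$.

Write $(1-v)^\rho=1-\sum_{j\ge1}e_jv^j$, where all $e_j\ge0$. Expand the logarithm. The mean change from adding a clause, and from adding a warning, is respectively
\[
-\sum_{\mathbf j}e_{\mathbf j}\,\E\la Q_{\mathbf j}^3\ra\qquad\text{and}\qquad-\sum_{\mathbf j}e_{\mathbf j}\,a_{\mathbf j}^2\,\E\la Q_{\mathbf j}\ra .
\]
The sums run over tuples $\mathbf j=(j_1,\ldots,j_r)$, with $e_{\mathbf j}=\frac1r\prod_ie_{j_i}q^{j_i}$ and $a_{\mathbf j}=\E\prod_i\E'X^{j_i}$. To define $Q_{\mathbf j}$, draw $r$ independent copies of the $X$'s tilted by $Z^\rho$, and draw $j_i$ Gibbs states under the $i$th copy. Then $Q_{\mathbf j}$ is the fraction of literals blocked in all these states. Since $Q^3-3Qa^2+2a^3\ge0$, the derivative in $t$ is at most
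\[
2\alpha\sum_{\mathbf j}e_{\mathbf j}a_{\mathbf j}^3=-2\alpha\,\E\log\E'(1-qX_1X_2X_3)^\rho .
\]
At $t=0$ the variables decouple. At $t=1$ the value is $o(1)$, by Theorem~\ref{thm:av}(a). Letting $n\to\infty$ and then $q\to1$ gives
\[
\E\log\E'\tilde z^{\rho}-2\alpha\,\E\log\E'(1-X_1X_2X_3)^\rho\ge0 .
\]
At $\rho=1$ the left side is $\Sigma=0$, so its left derivative there is at most $0$. This derivative is $\cF$. The limits pass through $\E$ because $\log\E'\tilde z^\rho$ is convex in $\rho$ and lies in $[\log z,0]$, and similarly for the second term.
\end{proof}

\subsection{The Leading Eigenfunction}

For functions $h$ with $h(0)=0$, let $\|h\|^2=\mu\big(h^2/(\eta(1-\eta))\big)$, with $0/0=0$. For a clause with surveys $\eta_1,\eta_2$, write $p=\eta_1\eta_2$, $h_i=h(\eta_i)$ and $\hat h=h_1\eta_2+\eta_1h_2$.

\begin{lemma}\label{lem:eigen}
There is $h\ge0$ with $h(0)=0$, $\mu(h)=1$ and $\|h\|<\infty$, such that the law $\sigma=h\mu$ satisfies $\sigma(\cT\phi)=\lambda\sigma(\phi)$ for all bounded $\phi$.
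\end{lemma}

\begin{proof}
Define $\cL h$ by $\cL h(w)=\E\big[f\sum\hat h/(1-p)\,\big|\,w\big]$, where the sum runs over the clauses in $\pi_+$. By the Mecke formula, $\mu(\phi\,\cL h)=\mu(h\,\cT\phi)$. Note that $f^2/(w(1-w))=\pi_+\pi_-/(1-\pi_+)$, and that $1-\pi_+$ is at least the strength of each clause in the sum. For $h\ge0$, apply Jensen's inequality, and separate the square of the sum into equal and distinct clauses. The Mecke formula gives
\[
\|\cL h\|^2\le de^{-2\omega_1}\,\E\frac{\hat h^2}{p(1-p)}+d^2\left(\E\frac{\hat h}{\sqrt p}\right)^2
\le2da_1e^{-2\omega_1}\|h\|^2+C\mu\left(\frac h{\sqrt{\eta(1-\eta)}}\right)^2 .
\]
Since $a_1\ge0.36$, we have $2da_1e^{-2da_1^2}<0.88$. Split the last integral according to whether $\eta(1-\eta)$ is small, and use the Cauchy--Schwarz inequality on the small part. For any $c>0$, this bounds it by $c\|h\|+C_c\,\mu(h)$. Hence
\[
\|\cL h\|^2\le0.9\|h\|^2+C\mu(h)^2 .
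\]
Apply $\lambda^{-L}\cL^L$ to the function $\eta(1-\eta)$. By Lemma~\ref{lem:cone}(a), the means of these iterates are bounded above and away from $0$. Since $\lambda\ge1$, their norms are bounded. Any weak limit point of their Ces\`aro averages is a nonzero nonnegative eigenfunction of the bounded operator $\cL$, with eigenvalue $\lambda$.
\end{proof}

By \eqref{eq:psi} and the symmetry between $u$ and $w$, the eigenvalue equation gives, for fixed $v\in[0,1)$,
\begin{equation}\label{eq:eig}
d\,\E\frac{\hat hf}{\psi(p,v)}=d\,\E\frac{\hat hf}{\psi(v,p)}=\lambda\,\sigma\left(\frac1{1-v\eta}\right).
\end{equation}

\subsection{Expansion to Third Order}

Let $\chi=\delta_{0.7}-0.3\,\delta_0-0.7\,\delta_1$, a signed measure with mass and mean zero. Put
\[
J_r=\int\Lambda(1-X_1\cdots X_r)\,d\chi^{\otimes r},\qquad J_\oplus=\int\Lambda\big(1-(X_1\oplus X_2)X_3\big)\,d\chi^{\otimes3}.
\]
Direct evaluation gives
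\begin{align*}
J_2&=\Lambda(0.51)-1.4\Lambda(0.3)=0.1622\ldots,\\
J_3&=\Lambda(0.657)-2.1\Lambda(0.51)+1.47\Lambda(0.3)=-0.08578\ldots,\\
J_\oplus&=\Lambda(0.363)-0.6\Lambda(0.51)-0.49\Lambda(0.3)=0.01518\ldots.
\end{align*}
Define also
\[
C_r=\E\frac{h_1\cdots h_r\,\eta_{r+1}\cdots\eta_3}{1-\eta_1\eta_2\eta_3}\quad(r=1,2,3),\qquad
C_\oplus=\E\frac1{1-(p'\oplus p'')\eta'} .
\]
In $C_\oplus$, we take $\eta'\sim\sigma$, and each of $p',p''$ is a sample from $\sigma$ times a sample from $\tau$. All these samples are independent.

\begin{lemma}\label{lem:cubic}
We have $\lambda=1$, the constants $C_3,C_\oplus$ are finite, and $6\omega_1J_\oplus C_\oplus\le|J_3|C_3$.
\end{lemma}

\begin{proof}
For small $\eps>0$, let $h^\eps$ equal $h$ where $\eps h\le\eta(1-\eta)$, and $0$ elsewhere. Then $\Ber(\eta)+\eps h^\eps(\eta)\chi$ is a probability law with mean $\eta$. We use it as the kernel in Lemma~\ref{lem:info}. We first compute with $h$ in place of $h^\eps$, and justify this at the end.

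The law of $X_1X_2$ is $\Ber(p)+\varrho$, where $\varrho=\eps\hat h\chi+\eps^2h_1h_2\chi^{(2)}$ and $\chi^{(2)}$ is the image of $\chi^{\otimes2}$ under multiplication. The measure $\varrho$ has mass and mean zero. Expand $\E'\Lambda(\tilde z)$ by choosing $i$ clauses of the literal and $j$ clauses of its negation to receive $\varrho$. The other clauses make Bernoulli requests, and there are three cases.
\begin{itemize}
\item If they make requests on both sides, then $\tilde z=0$ and there is no contribution.
\item If they make requests only at the negation, then $\tilde z$ is the product of $1-X_1X_2$ over the $i$ chosen clauses. Since $\Lambda(vv')=v\Lambda(v')+v'\Lambda(v)$, the integral vanishes unless $(i,j)=(1,0)$. The opposite side is symmetric.
\item If they make no requests, the integral vanishes unless $i,j\ge1$.
\end{itemize}
By the Mecke formula,
\begin{equation}\label{eq:expand}
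\E\frac{\E'\Lambda(\tilde z)}z=2d\left(2\eps C_1J_1+\eps^2C_2J_2\right)
+\sum_{i,j\ge1}\frac{d^{i+j}}{i!\,j!}\,\E\left[\frac f{\psi(P,Q)}\int\Lambda(1-\tilde P\tilde Q)\,d\varrho_1\cdots d\varrho_{i+j}\right].
\end{equation}
Here $P,Q$ are the $\oplus$-sums of the chosen strengths on the two sides, and $\tilde P,\tilde Q$ are the $\oplus$-sums of the integration variables.

We have $\psi(P,Q)\ge f(1-PQ)\ge f\sqrt{(1-P)(1-Q)}$. Also $\E[\hat h/\sqrt{1-p}]$ and $\E[h_1h_2/\sqrt{1-p}]$ are finite, because $\|h\|<\infty$. So \eqref{eq:expand} is an absolutely convergent power series in $\eps$. By \eqref{eq:eig}, the term $(i,j)=(1,1)$ equals
\[
2d\lambda\left(\eps^2C_2J_2+\eps^3C_3J_3\right)+O(\eps^4).
\]
Again by \eqref{eq:eig}, the terms $(2,1)$ and $(1,2)$ together equal $\lambda\kappa^2\eps^3C_\oplus J_\oplus+O(\eps^4)$. In particular $C_3$ and $C_\oplus$ are finite. All other terms are $O(\eps^4)$. The second expectation in $\cF$ is exactly $3\eps C_1J_1+3\eps^2C_2J_2+\eps^3C_3J_3$. Since $2d=3\alpha$, the linear terms cancel, and
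\begin{equation}\label{eq:F}
\cF=3\alpha(\lambda-1)C_2J_2\,\eps^2+\left[(3\lambda-2)\alpha C_3J_3+\lambda\kappa^2C_\oplus J_\oplus\right]\eps^3+o(\eps^3).
\end{equation}

Now restore $h^\eps$. The linear terms still cancel exactly. We have $\mu(h-h^\eps)=o(\eps)$, since $\|h\|<\infty$. The quadratic coefficients are bounded bilinear forms in $h\in L^1(\mu)$, because $\psi(P,Q)\ge f(1-Q)$ and $\E(1-\eta)^{-1}<\infty$. So they change by $o(\eps)$. The cubic coefficients change by $o(1)$, by dominated convergence, and the remainder is still $O(\eps^4)$. Thus \eqref{eq:F} holds for our kernel.

By Lemma~\ref{lem:info}, $\cF\le0$. Since $C_2J_2>0$, this forces $\lambda=1$, and then the cubic coefficient is at most $0$. Finally $\kappa^2=6\alpha\omega_1$.
\end{proof}

\subsection{Completing the Proof of Stability}

By Lemma~\ref{lem:cubic} and \eqref{eq:a1}, we have $a_1>0.403$ and $\omega_1>1.039$. By Lemma~\ref{lem:cone}(b), we have $2\omega_1\ge e^{\omega_1}-1$. This gives $\omega_1<1.257$ and $a_1<0.4432$.

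\begin{lemma}\label{lem:numbers}
We have $c_2<1$ and $c_1(1+\omega_2/\omega_1)\le2$.
\end{lemma}

\begin{proof}
We first show $\omega_2\le\omega_1-0.32$. Suppose not, and put $v=\E\pi_+=e^{-da_1^2}<0.354$. Then
\[
\E[\pi_+(1-\pi_+)]=v(1-e^{\omega_2-\omega_1})\le0.274\,v .
\]
Tilt the law of $\pi_\pm$ by $1-\pi_\pm$. The tilted mean $v'$ satisfies $v'\le0.274\,v/(1-v)<0.151$. Use the identity $f=\pi_+\pi_-+(1-\pi_+)(1-\pi_-)f$, and apply \eqref{eq:jensen} to the tilted laws. This gives
\[
1-2a_1=\E f\le v^2+(1-v)^2\frac{v'}{2-v'}\le0.85\,e^{-2da_1^2}+0.15\,e^{-da_1^2}.
\]
The right side is convex in $a_1\in[0.403,0.4432]$. At the two endpoints it is less than $0.160$ and $0.112$, while the left side equals $0.194$ and $0.1136$. This is a contradiction.

Put $\omega=\omega_1-0.32>0.719$. Since $\omega_2\le\omega$,
\[
c_2\le2e^{-0.32}\frac{\omega}{e^{\omega}-1}\le2e^{-0.32}\frac{0.719}{e^{0.719}-1}<0.993 .
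\]
The second claim says $\omega_1+\omega_2\le e^{\omega_1}-1$. It holds because $2\omega_1-0.32\le e^{\omega_1}-1$ for all $\omega_1\ge1.039$.
\end{proof}

\begin{lemma}\label{lem:compare}
We have $C_3\le C_\oplus$.
\end{lemma}

\begin{proof}
Let $\sigma_r$ and $\tau_r$ denote moments. We claim that $\sigma_r\le c_1\tau_r$. Put $\phi_0(\eta)=\eta^r$ and $\phi_{j+1}=\cT\phi_j-\cT\phi_j(0)\in\cC$. These functions are uniformly bounded by Lemma~\ref{lem:cone}(a), since $\lambda=1$. By \eqref{eq:cone} and $c_2<1$,
\[
\sum_{j\ge0}\cT\phi_j(0)\le c_1\tau_r\qquad\text{and}\qquad\tau(\phi_j)\to0 .
\]
By the Cauchy--Schwarz inequality, $\sigma(\phi_j)\le\|h\|\,\mu(\eta\phi_j^2)^{1/2}\to0$. The eigenvalue equation gives $\sigma(\phi_j)=\cT\phi_j(0)+\sigma(\phi_{j+1})$. Summing over $j$ proves the claim.

For $r\ge1$ we have $\tau_r^2\le\tau_1^2=\omega_2/\omega_1$. So Lemma~\ref{lem:numbers} gives $\sigma_r(1+\tau_r^2)\le2\tau_r$. Since $(p'\oplus p'')^r\ge(p')^r\oplus(p'')^r$,
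\[
\E(p'\oplus p'')^r\ge2\sigma_r\tau_r-\sigma_r^2\tau_r^2\ge\sigma_r^2 .
\]
Therefore $C_\oplus=\sum_{r\ge0}\sigma_r\,\E(p'\oplus p'')^r\ge\sum_{r\ge0}\sigma_r^3=C_3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
Lemmas~\ref{lem:cubic} and~\ref{lem:compare} give $6\omega_1J_\oplus\le|J_3|<0.086$. But $6\omega_1J_\oplus>6(1.039)(0.0151)>0.094$. This contradiction shows that $\lambda<1$ for $k=3$, and \eqref{eq:a1} then gives $a_1>0.403$. The case $k\ge4$ is Lemma~\ref{lem:k4}.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that for every $k\ge3$, random $k$-SAT has a satisfiable phase in which all solutions are frozen and stable algorithms fail. Several questions remain.

\paragraph{The width of the hard phase.}
Our argument works in the limit $\alpha\to\alpha_s(k)$ and gives no explicit width. For $k=3$, the numerics of \cite{AZ08} suggest that the frozen phase begins near $4.254$. It would be interesting to prove an explicit bound, and to decide whether stable algorithms stop at this point or earlier.

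\paragraph{Unbounded message passing.}
We do not know whether SP guided decimation is stable when it is run to convergence or with backtracking, so Theorem~\ref{thm:hard} does not cover it. Corollary~\ref{cor:clusters} does apply to its outputs. To reach $\alpha_s(3)$, it would have to produce solutions with large cores, whereas the solutions found in \cite{MMW07,MPR16} have empty cores.

\paragraph{Other random CSPs.}
Section~\ref{sec:frozen} relies on a tight interpolation bound, the monotonicity of freezing, and strict stability. We expect it to adapt to random NAE-$k$-SAT and graph coloring whenever the one-step prediction for the threshold is known to be exact and strictly stable. Random graph $3$-coloring is the natural next case.

\end{document}
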